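# Effective uniqueness of billiard coding in arbitrary polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that two parallel billiard orbits at distance $L$ in a polygon hit the same finite sequence of edges. We prove that this sequence has a period $O(L^{-4}\log(2/L))$, whatever its length. No assumption is made on the angles or the holes, and slits are allowed. Without slits, the exponent improves to $3$. This removes the hypothesis on holes from Li's uniqueness theorem and makes that theorem polynomially effective. We also prove a sharp bound on the number of wide beams. For simple polygons we find, up to a logarithm, the rate at which a typical orbit is determined by its code. We deduce that the word complexity of every simple polygon is at least $cn^3/\log^2 n$.

## 1. Introduction

A *table* $Q$ is a bounded component of the complement of finitely many closed segments in the plane, any two of which meet at most in a common endpoint. The segments in $\partial Q$ are the *edges*, and their endpoints are the *vertices*. The table may have holes, and it may lie on both sides of an edge. A *slit* is a component of $\partial Q$ contained in a line. The table is *simple* if $\partial Q$ is a Jordan curve. We normalise $\operatorname{diam}Q=1$. The letters $c,C$ denote positive constants depending only on $Q$.

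An *$n$-orbit* is a billiard trajectory with $n$ links that starts and ends on edges and avoids the vertices. Its *code* is the sequence $w=(a_0,\dots,a_n)$ of edges it meets. For a finite or infinite code $w$, let $X(w)$ be the set of initial conditions $(q,v)$ with that code.

Two orbits are *parallel at distance $L$* if they start on the same edge, in the same direction, along lines at distance $L>0$. A word has *period* $p\ge1$ if $a_i=a_{i+p}$ whenever both letters are defined.

### Previous results

Galperin, Krüger and Troubetzkoy [GKT] proved that in a simply connected polygon a non-periodic infinite code belongs to at most one orbit. Li [L] extended this to polygons whose holes have non-zero minimal diameter, which excludes slits. Both proofs use uniform recurrence and give no rate. The same is true of the version used in Forni's recent work on periodic orbits [F].

The quantitative results I know are the following.

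* Scheglov [S1] bounded the splitting time of a beam in certain irrational triangles. His bound is at least exponential in the inverse width. It involves a number-theoretic function of the angles, whose finiteness he proves in special cases.
* Krueger, Nogueira and Troubetzkoy [KNT] bounded the size of a typical cell $X(w)$ from below. Effective uniqueness requires a bound from above.
* The number $P(n)$ of codes of $n$-orbits in a simple polygon satisfies $cn^2\le P(n)\le e^{o(n)}$, by Troubetzkoy [T] and Katok [K]. Growth is cubic for rational polygons [CHT, KNT], and $n^{3+o(1)}$ along a subsequence for topologically generic ones [KNT]. For almost every triangle it is $O(e^{n^\delta})$ for all $\delta>0$ [S2].

### New results

**Theorem 1.** *Let $Q$ be any table.*

*(a) If two $n$-orbits are parallel at distance $L$ and have the same code, then this code has a period at most $CL^{-4}\log(2/L)$.*

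*(b) If $Q$ has no slits, the code has a period at most $CL^{-3}\log(2/L)$.*

*(c) For every table and every non-periodic infinite sequence $\alpha$, the set $X(\alpha)$ has at most one point.*

The bounds do not depend on $n$. Any two $n$-orbits with the same code have directions within $C/n$, by (1) below. By Theorem 1, a code with least period $p$ also determines the orbit in a given direction up to a distance $C(p^{-1}\log 2p)^{1/4}$. For the tables considered by Li, the exponent is $1/3$.

A *beam* is a family of parallel orbits that issue from all points of a segment of an edge and have the same code. Let $b(w)$ be the supremum of the widths of beams with code $w$.

**Theorem 2.** *For every table, every $n$ and every $0<\varepsilon\le1$,*
$$\sum_{w:\ b(w)\ge\varepsilon}b(w)^3\le C\log(2/\varepsilon),$$
*where $w$ runs over codes of $n$-orbits. For the square, the reverse inequality holds with another constant when $\varepsilon$ is small and $n\ge n(\varepsilon)$.*

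Let $\nu=\sin\theta\,ds\,d\theta$ be the usual invariant measure of the billiard map. For the code $w$ of an $n$-orbit, put
$$d(w)=\sup\{\operatorname{dist}(q',q+\mathbb Rv)+n|v-v'|:\ (q,v),(q',v')\in X(w)\}.$$

**Theorem 3.** *For every simple polygon, every $n$ and every $0<\varepsilon\le 1$,*
$$\sum_{w:\ d(w)\ge\varepsilon}\nu(X(w))\le \frac{C\log(2/\varepsilon)}{\varepsilon n}.$$

Thus $n$ symbols determine most orbits to within $O(n^{-1}\log n)$ in transverse position and $O(n^{-2}\log n)$ in direction. The bound on $d(w)$ is optimal up to the logarithm. Indeed, outside a set of measure $C\varepsilon n$, no line carrying one of the $n$ links passes within $\varepsilon$ of a vertex, and then $d(w)\ge\varepsilon$.

**Theorem 4.** *For every simple polygon and all $n\ge2$,*
$$c\,\frac{n^3}{\log^2n}\le P(n)\le e^{C\log^2n}.$$

The lower bound follows from Theorem 3. The upper bound has a short independent proof, and it makes the zero-entropy theorem of [K, GKT] explicit.

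I do not know the optimal exponent in Theorem 1. The square shows that it is at least $1$.

**Sources of ideas.** Lemma 2 develops an interlacing argument that Li [L] uses for periodic limit codes. Proposition 5 is an analogue for cone surfaces of the free path estimate of Bourgain, Golse and Wennberg [BGW], and its proof is in the spirit of velocity averaging in kinetic theory. The upper bound in Theorem 4 combines the directional complexity bound of Gutkin and Troubetzkoy [GT] with a halving argument like Gusfield's for parametric shortest paths [G].

## 2. Bands

Let $\widehat Q$ be the closed convex hull of $Q$. It has diameter $1$ and area at most $1$.

**Lemma 1.** *An orbit makes boundedly many bounces per unit length. There is $c_0\in(0,1]$ such that any $m$ consecutive links have total length at least $c_0m-1$.*

*Proof.* Choose $r\in(0,1]$ such that any family of edges met by a set of diameter at most $r$ has a common point. If a piece of orbit of length at most $r$ has two or more bounces, all the edges it meets share a vertex. Unfolding fixes this vertex and turns the piece into a segment, which subtends an angle less than $\pi$ there. Each link subtends at least the smallest angle between two adjacent edges. So the piece has boundedly many bounces, and both claims follow. ∎

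Given a code, let $\sigma_i$ be the reflection in the line of $a_i$. Put $U_i=\sigma_1\cdots\sigma_i$ and $U_0=\mathrm{id}$. Applying $U_i$ to link $i$, which runs from $a_i$ to $a_{i+1}$, unfolds the orbit into a segment.

Two $n$-orbits with the same code unfold into segments whose initial points are within distance $1$, and likewise their final points. By Lemma 1, their initial directions satisfy
$$|v-v'|\le C/n.\tag{1}$$

For the rest of this section and in Section 3, fix two $n$-orbits with the same code that are parallel at distance $L\le1$. We call the pair a *band*. Corresponding links remain parallel at distance $L$, and we call the pair of $i$-th links *link $i$ of the band*. We use the following notation.

* $A_i$ is the *face* of bounce $i$: the edge $a_i$ together with the side on which the bounce occurs.
* $K_i\subset\widehat Q$ is the trapezoid spanned by the two $i$-th links. Its near and far ends lie in the interiors of $a_i$ and $a_{i+1}$. It may contain holes.
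* $M_i$ is the midpoint of the two bounce points on $a_i$. The *midline* of link $i$ is the oriented line $M_iM_{i+1}$.
* $\theta_i$ is the direction of this midline, and $y_i$ is the signed distance from it, positive on the left. We write $|\theta_i-\theta_j|$ for distance on the circle.

Choose coordinates $(x,y)$ in the unfolded plane so that $y=y_0$ and $U_iM_i=(\tau_i,0)$, with $0=\tau_0<\tau_1<\cdots$. Then $y\circ U_i=(-1)^iy_i$, and
$$c_0(j-i)-1\le\tau_j-\tau_i\le j-i\qquad(i\le j).$$
Every point of $U_i\widehat Q$ is within distance $1$ of both $(\tau_i,0)$ and $(\tau_{i+1},0)$.

We shall compare the band with its shift by an integer $p$. Suppose $m$ ranges over an interval, and $A_m=A_{m+p}$ for every $m$ in it except possibly the first. Since $y_m=-y_{m-1}\circ\sigma_m$, the function
$$y'=(-1)^m\,y_{m+p}\circ U_m^{-1}\tag{2}$$
does not depend on $m$. It is the signed distance, positive on the left, from the unfolded midline of the shifted band. The angle $\varphi=|\theta_m-\theta_{m+p}|$ is also constant, and $|\nabla(y-y')|\le\varphi$.

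Say that links $i$ and $j$ *split* if exactly one of the equalities $A_i=A_j$ and $A_{i+1}=A_{j+1}$ holds. The next lemma says that nearby links can split only near the point where their midlines cross.

**Lemma 2.** *Suppose that links $i$ and $j$ split, that $|y_i-y_j|<L$ on $\widehat Q$, and that $|\theta_i-\theta_j|\le\pi/2$. Then their midlines cross at a single point. This point is within distance $2$ of each of $M_i,M_{i+1},M_j,M_{j+1}$.*

*Proof.* Reversing time if necessary, assume $A_i=A_j$ and $A_{i+1}\ne A_{j+1}$. The affine function $h=y_i-y_j$ is not identically zero, since otherwise the links would coincide. We claim that it has a zero in $\widehat Q$.

If not, we may assume $0<h<L$ on $\widehat Q$. Let $\alpha$ be the forward ray from $a_i$ along $y_i=L/2$. Let $\beta$ be the forward ray from $a_i$ along $y_j=-L/2$. Each begins with an actual billiard link. Call the endpoints of these links $W\in\alpha$ and $Z'\in\beta$. On $\beta\cap\widehat Q$ we have $|y_i|<L/2$.

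On the far end of $K_i$, the function $y_j$ takes values on both sides of $-L/2$. This end lies strictly on the side $A_i$ of the line of $a_i$, so it meets the open ray $\beta$ at a point $Z$. Likewise the far end of $K_j$ meets the open ray $\alpha$ at a point $W'$. A link stops at the first edge it meets. Hence $W$ comes no later than $W'$, and $Z'$ no later than $Z$.

Let $f$ be an affine function that vanishes on $a_{i+1}$ and is negative on the near end of $K_i$. That end contains the origins of both rays. Since $f(W)=f(Z)=0$, we get $f(Z')\le0\le f(W')$. So $f$ vanishes at a point of the segment $Z'W'$.

This segment lies in the far end of $K_j$, and $|y_i|\le L/2$ on it. The zero of $f$ therefore lies on the far ends of both trapezoids, so $a_{i+1}=a_{j+1}$. Both links arrive from the side $f<0$, so $A_{i+1}=A_{j+1}$. This contradiction proves the claim.

Thus $h$ is non-constant, and the midlines cross at a point $X$. The zero set of $h$ is a line through $X$ making an angle at least $\pi/4$ with both midlines. It passes within distance $1$ of each of the four midpoints. Each midpoint is therefore within $\sqrt2$ of $X$. ∎

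Fix an even integer $k$ with $c_0k-1\ge13$. Since $n+1$ is always a period, in proving Theorem 1 we may assume that $n$ exceeds any given constant. Let $I=\mathbb Z\cap[n/4,3n/4]$. The *type* of $i\in I$ is $(A_{i-k},\dots,A_{i+k+1})$. There are boundedly many types.

Call $J\subset I$ a *cluster* if, for all $i,j\in J$,
$$|y_i-y_j|\le L/8\ \text{ on }\widehat Q,\qquad|\theta_i-\theta_j|\le L/(8n).$$
Let $\mu\in[1,n]$ be the largest size of a cluster.

**Lemma 3.** *The code has a period at most $Cn/\mu$.*

*Proof.* Classify the elements of a largest cluster by type and by residue modulo $k$. Let $N$ be the number of possible classes. If $\mu<4N$, use the period $n+1$. Otherwise some class contains indices $i$ and $i+p$ with
$$0<p\le Nn/\mu\le n/4.$$
Note that $k$ divides $p$. We show that $p$ is a period.

Let $[s,t]\subset[0,n-p]$ be the maximal interval containing $i$ on which $A_m=A_{m+p}$. It contains $[i-k,i+k+1]$. By (2), for $s-1\le m\le t$, whenever both links exist,
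$$|y_m-y_{m+p}|\le\frac L8+\frac{(n+1)L}{8n}\le\frac{3L}8\quad\text{on }\widehat Q.\tag{3}$$

If $s>0$, links $s-1$ and $s-1+p$ split. By Lemma 2, the unfolded midlines then cross within distance $2$ of $(\tau_s,0)$. If $t<n-p$, they cross within distance $2$ of $(\tau_t,0)$. Since $\tau_t-\tau_s\ge13$, these cannot both happen. If neither happens, we are done.

Suppose exactly one happens. Then $t-s\ge n/4\ge p$. Reversing time if necessary, we may assume $s=0$ and $p\le t<n-p$.

Let $\ell_0,\ell_1,\ell_2$ be the midlines of links $t+p,\ t,\ t-p$, in the plane of the table. The isometry
$$R=\sigma_{t+1}\cdots\sigma_{t+p}=\sigma_{t-p+1}\cdots\sigma_t$$
preserves orientation and satisfies $R\ell_0=\ell_1$ and $R\ell_1=\ell_2$.

Link $t+p$ splits from both link $t$ and link $t-p$. By (3), Lemma 2 applies to both pairs. Hence $X_1=\ell_0\cap\ell_1$ and $X_2=\ell_0\cap\ell_2$ are within distance $2$ of $M_{t+p}$, and $X_1$ is within distance $2$ of $M_t$. Also $|RM_{t+p}-M_t|=\tau_{t+p}-\tau_t\ge13$. Therefore
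$$|X_1-X_2|\le4,\qquad |RX_1-X_1|\ge9.$$

Since $\ell_0$ and $\ell_1$ cross, $R$ is a rotation through an angle of size $\varphi\in(0,1/8]$. The three lines are tangent to a circle about its centre, of some radius $r\ge0$. So
$$|RX_1-X_1|=2r\tan\tfrac\varphi2,\qquad |X_1-X_2|=r\left(\tan\varphi-\tan\tfrac\varphi2\right)\ge r\tan\tfrac\varphi2\ge\tfrac92 .$$
This is a contradiction. ∎

## 3. Proof of Theorem 1(a) and (c)

We find a large cluster by estimating one energy in two ways. Put
$$\eta=\frac{L}{k+48},\qquad g(u)=\operatorname{sign}(u)\,\mathbf 1_{|u|<\eta},\qquad G_i=g(y_i)\,\mathbf 1_{K_i}\in L^2(\mathbb R^2).$$
Then $\int g=0$ and $\int ug(u)\,du=\eta^2$.

For a type $\omega$ and a direction $\theta$, let $I(\omega,\theta)$ be the set of $i\in I$ of type $\omega$ with $|\theta_i-\theta|<\eta/2$. Define
$$E=\sum_\omega\int_0^{2\pi}\Big\|\sum_{i\in I(\omega,\theta)}G_i\Big\|_2^2\,d\theta
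=\sum_{\substack{i,j\in I\\ \text{same type}}}(\eta-|\theta_i-\theta_j|)_+\int G_iG_j.\tag{4}$$

### The lower bound

Consider $N$ links of one type. They all run from one face to one other face.

Suppose first that the two edges are not parallel. The trapezoids then cross the same wedge, of some angle $\gamma$, in the same sense. The length of the chord $K_i\cap\{y_i=u\}$ is affine in $u$ and increases away from the apex. Its slope therefore has the same sign for all these links.

The absolute value of the slope is $\sin\gamma/(\sin\alpha\sin\beta)\ge\sin\gamma$, where $\alpha,\beta$ are the angles between the chord and the two edges. Hence the integrals $\int G_i$ all have the same sign, and each has size at least $\eta^2\sin\gamma$.

Suppose instead that the edges lie on parallel lines at distance $D>0$. Let $u$ be the Cartesian coordinate along these lines, increasing to the left of the links, with origin in $\widehat Q$. Then $\kappa_i=\partial y_i/\partial u\in(0,1]$, and
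$$\int uG_i=D\eta^2/\kappa_i^2\ge D\eta^2.$$

Test $\sum G_i$ against $\mathbf 1_{\widehat Q}$ in the first case and against $u\mathbf 1_{\widehat Q}$ in the second. This gives $\|\sum G_i\|_2\ge cN\eta^2$. Moreover $\sum_\omega\int\#I(\omega,\theta)\,d\theta=\eta\,\#I$. By Cauchy–Schwarz,
$$E\ge c\,\eta^6n^2.\tag{5}$$

### The upper bound

Partition the ordered pairs in (4) into *runs*. A run is a maximal sequence $(m,m+p)$, $s\le m\le t$, of pairs in $I^2$ whose two entries have the same type. Along a run, (2) defines a function $y'$ and an angle $\varphi$. Only runs with $\varphi<\eta$ contribute to $E$.

Let $H_m$ be the half-plane that the unfolded band enters at bounce $m$. It is bounded by the line of $U_ma_m$. Up to null sets, $U_mK_m$ and $U_mK_{m+p}$ are the parts of the strips $|y|\le L/2$ and $|y'|\le L/2$ in $H_m\setminus H_{m+1}$. Within the first strip, the half-planes $H_m$ are nested. Hence the sum over a run is
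$$\Gamma:=\sum_{m=s}^t\int G_mG_{m+p}=\int_{H_s\setminus H_{t+1}}g(y)g(y').$$
The integrand vanishes outside $\Pi=\{|y|<\eta,\ |y'|<\eta\}$. Since each link has length at most $1$,
$$|\Gamma|\le\min(2\eta n,\ 4\eta^2/\sin\varphi).\tag{6}$$

Call a pair $(i,j)\in I^2$ *exceptional* if one entry is an endpoint of $I$, $|\theta_i-\theta_j|<\eta$, and $|y_i-y_j|<3\eta$ on $\widehat Q$.

**Lemma 4.** *A run with $\varphi<\eta$ and no exceptional pair has $\Gamma\le0$.*

*Proof.* Suppose $\partial H_{t+1}$ meets $\Pi$. A common point lies on the far end of $U_tK_t$ and has $|y-y'|<2\eta$. Thus $|y-y'|<3\eta$ on $U_t\widehat Q$.

Since $(t,t+p)$ is not exceptional, neither entry is an endpoint of $I$. The run therefore stops because the next two types differ. This means that links $m=t+k+1$ and $m+p$ split. Formula (2) remains valid up to this $m$, and on $U_m\widehat Q$ we have
$$|y-y'|<2\eta+(k+2)\eta<L.$$
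By Lemma 2, $\varphi>0$, and the unfolded midlines cross at a point $(x_*,0)$ with $x_*\ge\tau_m-2>\tau_{t+1}$. So the centre of the parallelogram $\Pi$ lies inside $H_{t+1}$.

Symmetrically, suppose $\partial H_s$ meets $\Pi$. Then links $s-k-1$ and $s-k-1+p$ split. It follows that $\varphi>0$ and that the centre of $\Pi$ lies inside the complement $H_s^c$.

If $\varphi=0$, a non-empty $\Pi$ would be an infinite strip meeting $\partial H_{t+1}$, which we have just excluded. So $\Gamma=0$ in this case.

Now let $\varphi>0$, and write $\Psi(H)=\int_Hg(y)g(y')$. Using $(y,y')$ as coordinates gives $\Psi(\mathbb R^2)=0$. Hence
$$\Gamma=-\Psi(H_s^c)-\Psi(H_{t+1}).$$
Let $H$ be either of these two half-planes. It suffices to show $\Psi(H)\ge0$.

If $\partial H$ misses $\Pi$, then $\Psi(H)=0$. Otherwise $H$ contains the centre of $\Pi$ in its interior. Both midlines cross $\partial H$ in the same sense, so $\partial H$ has an equation $y'=ay+b$ with $a>0$. The map $(y,y')\mapsto(-y,-y')$ preserves the integrand, so we may assume $H=\{y'<ay+b\}$ with $b>0$.

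Put $\psi(u)=(\eta-|u|)_+$, so that $\int_{-\infty}^ug=-\psi(u)$. Then
$$\Psi(H)=\frac1{\sin\varphi}\int_0^\eta\big(\psi(b-au)-\psi(b+au)\big)\,du\ge0,$$
because $|b-au|\le b+au$. ∎

It remains to sum (6) over exceptional pairs, each of which lies in at most one run. Fix an endpoint $e$ of $I$ and an integer $q\ge0$. Consider the indices $j$ for which $(e,j)$ is exceptional and
$$q\eta/n\le|\theta_j-\theta_e|<(q+1)\eta/n.$$
Since $6\eta\le L/8$, they form at most two clusters, so there are at most $2\mu$ of them. For each, the right side of (6) is at most $C\eta n/(q+1)$.

There are at most $n$ indices $j$ in total, so those with $q>n/\mu$ contribute at most $C\eta n\mu$ altogether. The weights in (4) are at most $\eta$. Therefore
$$E\le C\eta^2n\mu\log(2n/\mu).$$
Comparing with (5) gives $n/\mu\le CL^{-4}\log(2n/\mu)$, and hence
$$n/\mu\le CL^{-4}\log(2/L).$$
Lemma 3 now proves (a).

For (c), suppose $X(\alpha)$ contains two points. By (1) they have the same direction, so they are parallel at some distance $L>0$. By (a), every prefix of $\alpha$ has a period in one fixed finite set. Some member of this set is a period of infinitely many prefixes, and hence of $\alpha$. ∎

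## 4. Long rectangles on a flat surface

Glue two oppositely oriented copies of $Q$ along corresponding faces, omitting the vertices. The result is a connected oriented flat surface $S^\circ$. Its completion $S$ is compact, and $\Sigma=S\setminus S^\circ$ is a non-empty finite set of cone points. Billiard orbits lift to geodesics of $S^\circ$. Let $dz$ be Liouville measure, area times angle, on the unit tangent bundle of $S^\circ$.

Fix $T\ge1$ and put $R_r=(-T,T)\times(-r,r)$. For a unit vector $z$, let $\rho_T(z)$ be the largest $r\le1$ for which there is an orientation-preserving local isometry $\iota_z:R_r\to S^\circ$ sending the vector $e_1$ at the origin to $z$. Put $\rho_T(z)=0$ if there is none. This is a Borel function, since immersibility of a closed rectangle is an open condition on $z$.

**Proposition 5.** *For $T\ge1$ and $0<\varepsilon\le1$,*
$$\int_{\{\rho_T\ge\varepsilon\}}\rho_T\,dz\le\frac{C\log(2/\varepsilon)}T.$$
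*In particular, $\{\rho_T\ge\varepsilon\}$ has measure at most $C\log(2/\varepsilon)/(\varepsilon T)$.*

*Proof.* For $z\in\Omega=\{\rho_T\ge\varepsilon\}$, let $r(z)$ be the largest power of $2$ not exceeding $\rho_T(z)$. Put
$$\Omega_r=\{z\in\Omega:r(z)=r\},\qquad B=\int_\Omega r(z)\,dz.$$
It suffices to bound $B$.

Fix a smooth $\chi\ge0$ supported in $[-\frac12,\frac12]$ with $\int\chi=1$. Set $f_r(x,y)=\chi(x/T)\chi(y/r)$. Let $F_z$ be the push-forward of $f_{r(z)}$ by $\iota_z$, obtained by summing over preimages, and put
$$F=\int_\Omega F_z\,dz.$$

Each point of the support of $F_z$ is the centre of an immersed disc of radius $\varepsilon/4$. So all $F_z$ are supported in the compact set $\{\operatorname{dist}(\cdot,\Sigma)\ge\varepsilon/4\}$. The injectivity radius is bounded below there. For fixed $T$ and $\varepsilon$, the $F_z$ and their derivatives are therefore bounded uniformly in $z$. Thus $F$ is smooth, and
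$$\int_SF=TB.\tag{7}$$

*Step 1: a Poincaré inequality.* Use polar coordinates $(\varrho,\omega)$ on a disc $D$ of small fixed radius $r_0$ about a cone point. Since $F=0$ for $\varrho<\varepsilon/4$, Cauchy–Schwarz gives
$$F(\varrho,\omega)^2\le C\log(2/\varepsilon)\int_0^{r_0}|\partial_uF(u,\omega)|^2\,u\,du.$$
Hence $\int_DF^2\le C\log(2/\varepsilon)\|\nabla F\|_2^2$. By the ordinary Poincaré inequality on the connected polyhedral surface $S$, the means of $F$ over $D$ and over $S$ differ by at most $C\|\nabla F\|_2$. Therefore
$$\Big(\int_SF\Big)^2\le C\log(2/\varepsilon)\,\|\nabla F\|_2^2.\tag{8}$$

*Step 2: a planar estimate.* Let $\mathcal G$ be the group of orientation-preserving isometries of the plane. Identify $\gamma\in\mathcal G$ with the unit vector to which it sends $e_1$ at the origin, and give $\mathcal G$ the measure area times angle. For $r'\le r\le1$, put
$$\Phi(\gamma)=\Big|\int_{\mathbb R^2}\nabla f_r\cdot\nabla(f_{r'}\circ\gamma^{-1})\Big|.$$
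We claim that
$$\int_{\mathcal G}\Phi(\gamma)\,d\gamma\le CTr'.\tag{9}$$

Let $\gamma$ have rotation angle $\varphi$. Put $s=|\sin\varphi|$ and $\xi_1'=\xi_1\cos\varphi+\xi_2\sin\varphi$. By Plancherel's theorem,
$$\Phi(\gamma)\le CT^2rr'\int|\xi|^2\,|\hat\chi(T\xi_1)|\,|\hat\chi(r\xi_2)|\,|\hat\chi(T\xi_1')|\,d\xi.$$
Bounding $|\hat\chi(T\xi_1')|$ by a constant gives $\Phi\le CTr'/r^2$.

Alternatively, bound $|\hat\chi(r\xi_2)|$ by a constant and use the variables $(\xi_1,\xi_1')$. We have $d\xi=s^{-1}d\xi_1d\xi_1'$ and $|\xi|\le2(|\xi_1|+|\xi_1'|)/s$. This gives $\Phi\le Crr'/(T^2s^3)$. Combining the two bounds,
$$\Phi(\gamma)\le\frac{CTrr'}{(r+Ts)^3}.$$

For fixed $\varphi$, the translations for which the two supports meet fill an area at most $CT(r+Ts)$. Hence
$$\int_{\mathcal G}\Phi\le CT^2rr'\int_0^{2\pi}\frac{d\varphi}{(r+T|\sin\varphi|)^2}\le CTr',$$
which is (9).

*Step 3: unfolding the overlaps.* Let $z\in\Omega_r$ and $z'\in\Omega_{r'}$, with $r'\le r$. Let $\mathcal G(z,z')$ be the set of $\gamma\in\mathcal G$ such that $R_r\cap\gamma R_{r'}$ is non-empty and $\iota_z=\iota_{z'}\circ\gamma^{-1}$ on it.

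Suppose $\zeta\in R_r$ and $\zeta'\in R_{r'}$ satisfy $\iota_z\zeta=\iota_{z'}\zeta'$. There is a unique $\gamma$ with $\gamma\zeta'=\zeta$ for which $\iota_z$ and $\iota_{z'}\circ\gamma^{-1}$ agree near $\zeta$. These local isometries then agree on the whole convex set $R_r\cap\gamma R_{r'}$. Consequently
$$\int_S\nabla F_z\cdot\nabla F_{z'}=\sum_{\gamma\in\mathcal G(z,z')}\int_{\mathbb R^2}\nabla f_r\cdot\nabla(f_{r'}\circ\gamma^{-1}).\tag{10}$$

Now fix $z$ and $r'$. Take $\gamma\in\mathcal G(z,z')$ and put $\kappa=\iota_{z'}\circ\gamma^{-1}$. Suppose that $\gamma'\in\mathcal G(z,z'')$, where $z''\in\Omega_{r'}$, and that $\gamma'$ is equal or sufficiently close to $\gamma$.

Then $\kappa$ and $\iota_{z''}\circ\gamma'^{-1}$ both agree with $\iota_z$ on a common non-empty open set. So they agree on $\gamma R_{r'}\cap\gamma'R_{r'}$, which contains $\gamma'(0)$. It follows that $z''=D\kappa(\gamma')$.

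Thus $\gamma$ determines $z'$, and the map $\gamma\mapsto z'$ is locally a restriction of the measure-preserving local diffeomorphism $D\kappa$. Its domain is Borel, being locally the preimage of $\Omega_{r'}$ under $D\kappa$. By change of variables and (9),
$$\int_{\Omega_{r'}}\ \sum_{\gamma\in\mathcal G(z,z')}\Phi(\gamma)\,dz'\le\int_{\mathcal G}\Phi\le CTr'.$$

Sum over the powers of two $r'\le r(z)$, and use (10) and the symmetry between $z$ and $z'$. We obtain
$$\|\nabla F\|_2^2\le CT\int_\Omega r(z)\,dz=CTB.$$
With (7) and (8), this gives $T^2B^2\le C\log(2/\varepsilon)\,TB$, as required. ∎

## 5. Proofs of Theorem 1(b) and Theorem 2

We need one geometric observation. Two distinct billiard links that leave the same face and arrive at the same face bound, together with the two edges, a convex quadrilateral or at most two triangles. These two edges do not enter the interior of such a region, and no other edge meets its boundary. Therefore:

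$(*)$ *Any component of $\partial Q$ that meets the interior of the region lies entirely in that interior.*

### Proof of Theorem 1(b)

Since there are no slits, there is $L_0>0$ such that no component of $\partial Q$ fits in a strip of width $L_0$. For $L\ge L_0$, part (a) suffices. Let $L<L_0$ and let $n$ be large.

By $(*)$, the interior of each $K_i$ lies in $Q$. Map $U_iK_i$ by $U_i^{-1}$ into the copy of $Q$ given by the parity of $i$. This defines a local isometry $\iota$ from the interior of the unfolded band to $S^\circ$. Its domain contains
$$(1,\tau_n-1)\times(-L/2,L/2).$$

Let $V$ be the set of planar unit vectors with base point $(x,y)$ and direction $\theta$ such that
$$\tau_{\min I}+1<x<\tau_{\max I}-1,\qquad|y|\le\frac L{32},\qquad|\theta|\le\frac L{32n}.\tag{11}$$
It has measure at least $cL^2$.

Put $T=c_0n/8$. The rectangle of half-length $T$ and half-width $L/4$ centred on any vector of $V$ lies in the domain of $\iota$. So $\rho_T\ge L/4$ on $D\iota(V)$. By Proposition 5, $D\iota(V)$ has measure at most $C\log(2/L)/(Ln)$.

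The map $D\iota$ preserves measure locally. Hence some vector $z$, based off the edges, has at least $cL^3n/\log(2/L)$ preimages in $V$. They lie in distinct trapezoids $U_iK_i$ with $i\in I$.

Project $z$ to the table. For each such $i$, we have $|y_i|\le L/32$ at the base point of $z$, and $\theta_i$ is within $L/(32n)$ of the direction of $z$. These indices therefore form a cluster. So $\mu\ge cL^3n/\log(2/L)$, and Lemma 3 completes the proof. ∎

### Proof of Theorem 2

For bounded $n$ the sum is bounded, so let $n$ be large. For each $w$ in the sum, choose a beam of width $L_w=b(w)/2$. As above, it gives a local isometry $\iota_w$ from the interior of the unfolded beam to $S^\circ$.

Define $V_w$ by (11) with $L=L_w$, but replace the condition on $x$ by $|x-c_0n/2|\le1$. Then $V_w$ has measure at least $cL_w^2/n$. With $T=c_0n/8$, we have $\rho_T\ge L_w/4$ on its image.

The resulting map from the disjoint union of the $V_w$ to the unit tangent bundle has bounded multiplicity. To see this, note that the line through a vector of $V_w$ stays inside the beam along its whole length. It therefore folds to an $n$-orbit with code $w$. This orbit starts at distance $c_0n/2+O(1)$ before the image vector $z$.

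Given $z$, Lemma 1 leaves boundedly many choices for the starting bounce. Each choice determines the orbit, the word $w$ and the vector of $V_w$. This proves bounded multiplicity. Proposition 5 now gives
$$\sum_w\frac{L_w^3}n\le C\int_{\{\rho_T\ge\varepsilon/8\}}\rho_T\,dz\le\frac{C\log(2/\varepsilon)}n.$$

For sharpness, take a square of side $a$ and coprime integers $u,v\ge1$. In the direction $(u,v)$, the lines through the unfolded vertices cut the bottom edge into $v$ intervals. Each interval carries an infinite beam of width $a/\sqrt{u^2+v^2}$.

By (1) and $(*)$, all these beams have different infinite codes. So any finite number of them have different codes for all large $n$. The sum in the theorem is then at least
$$a^3\sum_{\substack{\gcd(u,v)=1\\u^2+v^2\le a^2/\varepsilon^2}}\frac v{(u^2+v^2)^{3/2}}\ge c\log(2/\varepsilon)$$
for small $\varepsilon$. ∎

## 6. Simple polygons

In this section $Q$ is simple. We use the standard convexity of cells (see [K]) in the following form.

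**Lemma 6.** *Suppose two orbits with the same code unfold to the graphs of affine functions $\ell_0,\ell_1$, both traversed with $x$ increasing. Then every convex combination of $\ell_0$ and $\ell_1$ is the unfolding of an orbit with that code.*

*Proof.* Each edge has only one face, so the two graphs cross each unfolded edge in the same sense. An intermediate graph crosses the same edges, in the same sense and order, and lies between the two given graphs. Since $\partial Q$ is connected, $(*)$ shows that none of its links meets another edge. ∎

Taking the $x$-axis normal to the first edge shows that each cell $X(w)$ is connected. It is also open.

### Proof of Theorem 3

We may assume that $n$ is large. Put $\Lambda=c_0n/2$ and $T=\Lambda/16$.

Fix $w$ with $d(w)\ge\varepsilon$. Choose coordinates in which one orbit with code $w$ starts at the origin and unfolds along the positive $x$-axis. By (1), every orbit with code $w$ unfolds to the graph of an affine function of slope $O(1/n)$. Each unfolded orbit extends over $1\le x\le\Lambda$.

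Let $\mathcal K$ be the set of these affine functions. It is convex by Lemma 6. The measure $\nu$ is the standard isometry-invariant measure on lines. On $\mathcal K$ it is therefore uniformly comparable to Lebesgue measure in intercept and slope.

Since $d(w)\ge\varepsilon$, there are $\ell_0,\ell_1\in\mathcal K$ whose difference $\Delta=\ell_1-\ell_0$ satisfies
$$\max(|\Delta(0)|,|\Delta(\Lambda)|)\ge\delta:=c\varepsilon,$$
where we may take $\delta\le1$. As $\Delta$ is affine, $|\Delta|\ge\delta/2$ throughout $[0,\Lambda/4]$ or throughout $[3\Lambda/4,\Lambda]$. Let $t_w\in\{\Lambda/8,7\Lambda/8\}$ be the midpoint of such an interval.

The set $\mathcal K'=\frac12\mathcal K+\frac14(\ell_0+\ell_1)$ lies in $\mathcal K$ and has measure at least $c\,\nu(X(w))$. For $\ell\in\mathcal K'$ and $|\lambda|\le1/4$, convexity gives $\ell+\lambda\Delta\in\mathcal K$.

Over the chosen interval, these graphs sweep out all points within vertical distance $\delta/8$ of $\ell$. Folding is a local isometry into $S^\circ$ on the interior of the part of this region with $x>1$. Lift the orbit $\ell$ to $S^\circ$, starting in the first copy of $Q$. Its tangent vector then satisfies $\rho_T\ge\delta/16$ at all times in $[t_w,t_w+1]$.

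The map from an initial condition and a time to the tangent vector locally sends $\nu\times dt$ to Liouville measure. By Lemma 1, it has bounded multiplicity on each of the two time intervals involved. Summing over $w$ and applying Proposition 5 gives
$$\sum_{d(w)\ge\varepsilon}\nu(X(w))\le C\int_{\{\rho_T\ge\delta/16\}}dz\le\frac{C\log(2/\varepsilon)}{\varepsilon n}.\qquad∎$$

### Proof of Theorem 4

*Lower bound.* The directions occurring in $X(w)$ lie in an arc of length at most $Cd(w)/n$. For each direction, the transverse positions lie in an interval of length $d(w)$. Hence
$$\nu(X(w))\le Cd(w)^2/n.$$

Take $\varepsilon=K(\log n)/n$, with $K$ a large constant and $n$ large. By Theorem 3, the cells with $d(w)<\varepsilon$ carry at least half of the total measure. Each has measure at most $C(\log n)^2/n^3$. So $P(n)\ge cn^3/\log^2n$.

*Upper bound.* Let $e$ be the number of edges, and let $\gamma_1,\dots,\gamma_e$ be their directions. Fix an initial direction $\theta$. After at most $n$ reflections, the direction has the form $\pm\theta+2\sum m_j\gamma_j$ with integers $|m_j|\le n$. This leaves at most $Cn^e$ possibilities.

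Suppose an orbit with initial direction $\theta$ hits a vertex within $n$ links. Tracing backwards, its starting point is determined by the vertex, the direction of arrival and the number of links. There are therefore at most $Cn^{e+1}$ such starting points. The code is locally constant away from them. So at most $D=Cn^{e+1}$ codes of $n$-orbits admit any given initial direction, as in [GT].

Cut the code of a $2n$-orbit into two codes $u,v$ of $n$-orbits sharing the middle edge. Let $J_u$ be the set of possible directions just after the last bounce of $u$. Let $J'_v$ be the set of possible initial directions of $v$. Since cells are open and connected, these are open intervals in the half-circle of inward directions at the middle edge. They must intersect.

For a fixed middle edge, each direction belongs to at most $D$ of the intervals $J'_v$. By time reversal, it belongs to at most $D$ of the intervals $J_u$.

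When two open intervals intersect, one of them contains all points just to the right of the left endpoint of the other. Charge the pair to that left endpoint. Each word is charged at most $D$ times in each of its two roles. Therefore
$$P(2n)\le2D\,P(n)\le Cn^{e+1}P(n).$$
Iterating gives $\log P(2^j)\le Cj^2$ for $j\ge1$. Finally, $P$ is non-decreasing, because cells are open and almost every orbit continues forever. The bound follows for all $n\ge2$. ∎

## References

[BGW] J. Bourgain, F. Golse, B. Wennberg, *On the distribution of free path lengths for the periodic Lorentz gas*, Comm. Math. Phys. 190 (1998), 491–508.

[CHT] J. Cassaigne, P. Hubert, S. Troubetzkoy, *Complexity and growth for polygonal billiards*, Ann. Inst. Fourier 52 (2002), 835–847.

[F] G. Forni, *Existence of a periodic orbit for billiards in polygons*, arXiv:2606.10102.

[G] D. Gusfield, *Sensitivity analysis for combinatorial optimization*, PhD thesis, University of California, Berkeley, 1980.

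[GKT] G. Galperin, T. Krüger, S. Troubetzkoy, *Local instability of orbits in polygonal and polyhedral billiards*, Comm. Math. Phys. 169 (1995), 463–473.

[GT] E. Gutkin, S. Troubetzkoy, *Directional flows and strong recurrence for polygonal billiards*, in: International Conference on Dynamical Systems (Montevideo, 1995), Longman, 1996.

[K] A. Katok, *The growth rate for the number of singular and periodic orbits for a polygonal billiard*, Comm. Math. Phys. 111 (1987), 151–160.

[KNT] T. Krueger, A. Nogueira, S. Troubetzkoy, *On the complexity of polygonal billiards*, arXiv:2312.04133.

[L] Y. Li, *Uniqueness of billiard coding in polygons*, arXiv:1807.03606.

[S1] D. Scheglov, *Splitting time for irrational triangle billiards*, arXiv:1111.5871.

[S2] D. Scheglov, *Complexity growth of a typical triangular billiard is weakly exponential*, arXiv:1208.4679.

[T] S. Troubetzkoy, *Complexity lower bound for polygonal billiards*, Chaos 8 (1998), 242–244.
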